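\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\liea}{\mathfrak{a}}
\newcommand{\liez}{\mathfrak{z}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Sym}{Sym}

\title{The smallest linear counterexample to Hilbert's fourteenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

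\begin{abstract}
Let $k$ be a field of characteristic zero and let $N$ be a nilpotent Jordan block of size six. We show that the two-dimensional additive subgroup of $\GL(6;k)$ with Lie algebra spanned by $N$ and $N^3+N^4$ has an algebra of polynomial invariants which is not finitely generated: this algebra maps onto $k[X,XY,XY^2,\ldots]$. Every linear group in at most five variables has finitely generated invariants, so six is the least number of variables in which Hilbert's fourteenth problem for linear groups has a negative answer in characteristic zero. We also compute the Hilbert series of the example, and deduce that eight is the least dimension of a nilpotent Lie algebra whose enveloping algebra has a centre which is not finitely generated.
\end{abstract}

\maketitle

Let $k$ be a field of characteristic zero and let $G$ be a subgroup of $\GL(n;k)$. In its original invariant-theoretic form, Hilbert's fourteenth problem asks whether the $G$-invariant polynomials on $k^n$ form a finitely generated algebra. They do when $G$ is reductive, by Hilbert's own theorem, and when $G$ is the additive group $\Ga$, by a theorem of Weitzenb\"ock \cite{Se,We}. In general the difficulty lies in the unipotent radical $U$ of the Zariski closure of $G$, since the $G$-invariants are finitely generated whenever the $U$-invariants are.

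Nagata \cite{Na} gave a counterexample with $n=32$, and this raised the question of how many variables a counterexample needs. The number was lowered to $19$ by A'Campo-Neuen \cite{AN}, to $18$ by Steinberg \cite{St}, to $16$ by Mukai \cite{Mu}, to $13$ by Tanimoto \cite{Ta} and to $11$ by Freudenburg \cite{Fr}. Very recently Tevelev \cite[Theorem 1.1]{Te} found a counterexample with $n=7$ and $G\cong\Ga^2$. He also proved that linear actions of $\Ga^2$ in at most five variables have finitely generated invariants \cite[Theorem 6.1]{Te}.

The case of six variables was left open in \cite{Te}. A candidate is proposed there, namely the group with Lie algebra spanned by $N$ and $N^2$, where $N$ is a nilpotent Jordan block of size six. Its invariants form the Cox ring of a weighted blow-up of $\PP(3,4,5)$, and they would fail to be finitely generated if a vanishing statement of Nagata type \cite[Conjecture 1.5]{Te} held on this surface.

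In this paper we settle the case of six variables by using a different subgroup of the centraliser of $N$. For $1\le n\le 5$ let $D_n$ be the derivation of $k[x_0,\ldots,x_5]$ given by
\[
D_nx_i=x_{i-n},
\]
where $x_j=0$ for $j<0$. Thus $D_n$ acts on linear forms by the matrix $N^n$. These derivations commute and are locally nilpotent.

\begin{theorem}\label{mainthm}
Let $(a,b)\in\Ga^2$ act linearly on $k[x_0,\ldots,x_5]$ by
\[
\exp\bigl(aD_1+b(D_3+D_4)\bigr).
\]
Then the algebra of invariants $A=k[x_0,\ldots,x_5]^{\Ga^2}$ admits a surjective homomorphism onto the subalgebra $k[X,XY,XY^2,\ldots]$ of a polynomial ring $k[X,Y]$. In particular $A$ is not Noetherian, and so is not finitely generated.
\end{theorem}

This example has as few variables as possible, whatever group is allowed.

\begin{theorem}\label{thm:six}
Let $k$ be a field of characteristic zero. Every subgroup of $\GL(n;k)$ has a finitely generated algebra of polynomial invariants if and only if $n\le 5$.
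\end{theorem}

\begin{rem}
What is new in Theorem \ref{thm:six} is the failure for $n=6$; the essential case of the positive statement is \cite[Theorem 6.1]{Te}. We include a proof for $n\le5$ which treats all groups together and does not rely on \cite{Te}. Our argument does not decide \cite[Conjecture 1.5]{Te}, and we make no claim in positive characteristic.
\end{rem}

Theorem \ref{mainthm} has an application to Lie algebras. Dixmier \cite[4.9.20]{Di} observed that Nagata's example gives a nilpotent Lie algebra of dimension $45$ whose enveloping algebra has a centre which is not finitely generated. At the other extreme, Ooms \cite{Oo} described these centres explicitly in dimensions up to seven.

\begin{corollary}\label{cor:lie}
The least dimension of a nilpotent Lie algebra over $k$ for which the centre of the universal enveloping algebra is not finitely generated is eight.
\end{corollary}

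The proof of Theorem \ref{mainthm} is elementary. Inverting the invariant $x_0$ turns the action into one by translations, and identifies $A$ with the Rees algebra of a filtration on a polynomial ring $k[u,v,w]$. (Orders of vanishing along $x_0=0$ are used for the same purpose in \cite[\S5]{Te}.) The main point is that this filtration has an explicit basis on the slightly larger ring $k[u,v,w/u]$. A division algorithm in that ring produces a new invariant in each odd degree.

The strategy of finding invariants which behave like $XY^n$, while none behaves like a power of $Y$, goes back to Roberts \cite{Ro}. It was used by Daigle and Freudenburg \cite{DF} for a nonlinear action of $\Ga$ on five-dimensional affine space. In their example $Y$ corresponds to a variable whose derivative is the square of an invariant variable. Here the analogous part is played by the quadratic form $2x_0x_4-2x_1x_3+x_2^2$, which is killed by $D_1$ and $D_3$ and is sent to $2x_0^2$ by $D_4$.

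\medskip

The paper is arranged as follows. In \S1 we recall the classical results which we need. In \S2 we prove Theorem \ref{mainthm} and find the Hilbert series of $A$; this section uses nothing from \S1. Actions in at most five variables are treated in \S3, which completes the proof of Theorem \ref{thm:six}, and \S4 contains the application to enveloping algebras.

\section{Linear actions of reductive and unipotent groups}

In this section $k$ is algebraically closed of characteristic zero, and $V$ is a nonzero finite-dimensional vector space over $k$. We will use two finiteness theorems.

\begin{theorem}\label{thm:classical}
{\rm (i) (Hilbert; see \cite[\S3]{PV})} If a reductive group acts rationally on a finitely generated $k$-algebra, then the algebra of invariants is finitely generated.

{\rm (ii) (Weitzenb\"ock \cite{Se,We})} For any linear action of $\Ga$ on $V$ the algebra $k[V]^{\Ga}$ is finitely generated.
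\end{theorem}

A unipotent group is connected, has no nontrivial characters, and fixes a nonzero vector in each nonzero representation. Together with Rosenlicht's theorem on rational invariants, this gives the following standard facts (see \cite[\S\S2--3]{PV}).

\begin{lemma}\label{lem:unip}
Let $U\subseteq\GL(V)$ be a unipotent algebraic group. Then
\begin{enumerate}
\item $k[V]^U$ contains a nonzero linear form;
\item every factor in $k[V]$ of a nonzero invariant is invariant, so that $k[V]^U$ is a unique factorisation domain;
\item the transcendence degree of $k[V]^U$ is $\dim V-d$, where $d$ is the largest dimension of a $U$-orbit.
\end{enumerate}
\end{lemma}

In \S3 we will also need a criterion for contracting curves on a surface.

\begin{theorem}[Artin {\cite[Theorem 2.3]{Ar}}]\label{thm:artin}
Let $Z$ be a finite union of curves on a nonsingular projective surface $\Sigma$. Suppose that the intersection matrix of its components is negative definite, and that $\chi(\OO_W)\ge1$ for every nonzero effective divisor $W$ supported on $Z$. Then there is a morphism from $\Sigma$ onto a normal projective surface which contracts each connected component of $Z$ to a point and is an isomorphism elsewhere.
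\end{theorem}

\section{An action of $\Ga^2$ in six variables}

Now let $k$ be any field of characteristic zero. The algebra $A=\bigoplus_{e\ge0}A_e$ of Theorem \ref{mainthm} is the common kernel of $D_1$ and $D_3+D_4$, graded by degree in $x_0,\ldots,x_5$. We will prove the following more precise statement.

\begin{theorem}\label{thm:precise}
Give $X$ and $Y$ degrees $1$ and $2$. Then
\begin{enumerate}
\item there is a surjective homomorphism of graded algebras
\[
\pi:A\to k+Xk[X,Y]=k[X,XY,XY^2,\ldots];
\]
\item $A$ is not Noetherian, and every set of homogeneous generators of $A$ contains an element of each positive odd degree;
\item the Hilbert series of $A$ is
\[
\sum_{e\ge0}(\dim A_e)\,T^e=\frac{1+T^5}{(1-T)(1-T^2)^2(1-T^6)}-\frac{T^2}{(1-T^2)(1-T^6)}.
\]
\end{enumerate}
\end{theorem}

It is convenient to rescale the variables first. If $x_i'=(-3)^ix_i$ and the derivations $D_n'$ are defined by $D_n'x_i'=x_{i-n}'$, then $D_n=(-3)^nD_n'$, so that $D_3+D_4=-27(D_3'-3D_4')$. Dropping the primes, we assume for the rest of this section that
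\[
A=\ker D_1\cap\ker(D_3-3D_4).
\]

\subsection{Inverting $x_0$}

Define $p_1,\ldots,p_5$ by
\begin{equation}\label{eq:log}
1+\frac{x_1}{x_0}t+\cdots+\frac{x_5}{x_0}t^5\equiv\exp\Bigl(-\sum_{n=1}^5\frac{p_n}{n}t^n\Bigr)\pmod{t^6}.
\end{equation}
This is a triangular change of variables, so
\[
k[x_1/x_0,\ldots,x_5/x_0]=k[p_1,\ldots,p_5].
\]
For $f$ in this ring let $\deg f$ be its total degree \emph{in the variables $x_i/x_0$}. We extend this function to the field of fractions by $\deg(f_1/f_2)=\deg f_1-\deg f_2$.

The derivation $D_n$ multiplies the left hand side of \eqref{eq:log} by $t^n$ modulo $t^6$. It therefore acts on $k[p_1,\ldots,p_5]$ as $-n\,\partial/\partial p_n$. The common kernel of $D_1$ and $D_3-3D_4$ in this ring is thus
\[
B=k[p_2,\ p_4+4p_3,\ p_5]=k[u,v,w],
\]
where
\begin{equation}\label{eq:uvw}
u=p_2,\qquad v=\tfrac14(p_4+4p_3-p_2^2),\qquad w=p_5-10v+50u.
\end{equation}
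Since $x_0$ is invariant, we have
\begin{equation}\label{eq:rees}
A_e=\{x_0^ef : f\in B,\ \deg f\le e\}.
\end{equation}
Degrees can be computed by means of the following substitution.

\begin{lemma}\label{lem:subst}
Let $z,\theta_1,\ldots,\theta_5$ be indeterminates. The substitution $p_n\mapsto z^n+\theta_n$ embeds $k(p_1,\ldots,p_5)$ in $k(\theta_1,\ldots,\theta_5)(z)$, and $\deg f$ is the degree in $z$ of the image of $f$.
\end{lemma}

\begin{proof}
Write $\exp(-\sum_n\theta_nt^n/n)\equiv\sum_{i=0}^5\alpha_it^i \pmod{t^6}$. Then $\alpha_0=1$, and $\alpha_1,\ldots,\alpha_5$ are algebraically independent. As $\exp(-\sum_{n\ge1}z^nt^n/n)=1-zt$, the substitution sends $x_i/x_0$ to $\alpha_i-z\alpha_{i-1}$.

Let $f$ be a polynomial of degree $e$ in the $x_i/x_0$, with top homogeneous part $f_e\ne0$. Its image has degree at most $e$ in $z$, and the coefficient of $z^e$ is $(-1)^ef_e(1,\alpha_1,\ldots,\alpha_4)$, which is nonzero. This proves the lemma for polynomials, and hence for their quotients.
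\end{proof}

\subsection{A basis adapted to the degree}

Put
\begin{equation}\label{eq:rsg}
r=\frac{w}{u},\qquad s=v-r,\qquad g=r^2-u^3+20u^2-10us,
\end{equation}
and consider the polynomial ring in three variables
\[
C=k[u,v,r]=k[u,s,r].
\]
It contains $B=k[u,v,ur]$.

\begin{prop}\label{prop:basis}
The products
\begin{equation}\label{eq:basis}
u^hs^ir^\epsilon g^l\qquad(h,i,l\ge0,\ \ \epsilon\in\{0,1\})
\end{equation}
form a basis of $C$, and
\[
\deg(u^hs^ir^\epsilon g^l)=2h+2i+3\epsilon+2l.
\]
The degree of any nonzero element of $C$ is the largest degree of a basis element which occurs in its expansion.
\end{prop}

\begin{proof}
As a polynomial in $r$ over $k[u,s]$, the element $g$ is monic of degree two. Repeated division by $g$ shows that the products \eqref{eq:basis} form a basis.

We now make the substitution of Lemma \ref{lem:subst} and expand in descending powers of $z$, writing $O(z^j)$ for terms of degree at most $j$. Set
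\[
\mu=\tfrac12\theta_2,\qquad\nu=\theta_3+\tfrac14\theta_4-\mu^2,\qquad\kappa=\mu+5.
\]
Note that $\mu$ and $\nu$ are algebraically independent. From \eqref{eq:uvw} we get
\[
u=z^2+2\mu,\qquad v=z^3-\mu z^2+\nu,\qquad w=z^5-10z^3+10\kappa z^2+O(1).
\]
Dividing $w$ by $u$ gives
\begin{align*}
r&=z^3-2\kappa z+10\kappa+4\mu\kappa z^{-1}+O(z^{-2}),\\
s&=-\mu z^2+2\kappa z+(\nu-10\kappa)+O(z^{-1}).
\end{align*}
It follows that
\begin{align*}
r^2&=z^6-4\kappa z^4+20\kappa z^3+(4\kappa^2+8\mu\kappa)z^2+O(z),\\
u^3-20u^2&=z^6+(6\mu-20)z^4+(12\mu^2-80\mu)z^2+O(1),\\
10us&=-10\mu z^4+20\kappa z^3+(10\nu-100\kappa-20\mu^2)z^2+O(z).
\end{align*}
When the last two lines are subtracted from the first, the terms in $z^6$, $z^4$ and $z^3$ cancel, leaving
\[
g=\gamma z^2+O(z),\qquad\text{where }\ \gamma=20\mu^2+260\mu+600-10\nu.
\]
Hence $u^hs^ir^\epsilon g^l$ has leading term
\[
(-\mu)^i\gamma^l\,z^{2h+2i+3\epsilon+2l}.
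\]
The elements $\mu,\gamma,z$ are algebraically independent. Their exponents in this term determine $i$ and $l$, then $\epsilon$ by parity, and finally $h$. So the leading terms of the basis elements are linearly independent over $k$ and cannot cancel in any linear combination. The result now follows from Lemma \ref{lem:subst}.
\end{proof}

For $f\in B=k[u,v,w]$ let $\bar f(v)=f(0,v,0)\in k[v]$. Since $w=ur$, this is the image of $f$ in $C/uC=k[v,r]$.

\begin{lemma}\label{lem:lower}
If $f\in B$ and $\bar f$ has degree $n\ge1$ as a polynomial in $v$, then $\deg f\ge 2n+1$.
\end{lemma}

\begin{proof}
Expand $f$ in the basis \eqref{eq:basis} and reduce modulo $uC$. The basis elements with $h>0$ become zero. Since $g\equiv r^2$, those with $h=0$ become the distinct monomials $s^ir^{2l+\epsilon}$ of $C/uC=k[s,r]$. Therefore the coefficient of the basis element $s^{n-1}r$ in $f$ equals the coefficient of the monomial $s^{n-1}r$ in $\bar f(s+r)$. This is $n$ times the leading coefficient of $\bar f$, and it is nonzero because $k$ has characteristic zero. By Proposition \ref{prop:basis},
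\[
\deg f\ge\deg(s^{n-1}r)=2n+1.\qedhere
\]
\end{proof}

\subsection{Constructing invariants}

We next show that the bound in Lemma \ref{lem:lower} is attained for every $n$.

\begin{defn}\label{defn:order}
A monomial $m=u^hv^ir^j$ of $C$ is \emph{regular} if $h\ge j$, and \emph{polar} if $h<j$. Its \emph{weight} is
\[
\omega(m)=h+2i+2j.
\]
We order monomials by comparing the triples $(\omega(m),i,j)$ lexicographically. Writing $j=2l+\epsilon$ with $\epsilon\in\{0,1\}$, we attach to $m$ the basis element
\[
\widetilde m=u^hs^ir^\epsilon g^l.
\]
\end{defn}

The regular monomials are the monomials in $u,v,w$, so they form a basis of $B$. The order is compatible with multiplication, and each monomial has only finitely many predecessors. The leading monomial of $s=v-r$ is $v$. The leading monomial of $g$ is $r^2$, because $r^2$ has weight $4$ while $u^3$, $u^2$, $uv$ and $ur$ have weight at most $3$. Consequently
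\begin{equation}\label{eq:triangular}
\widetilde m=m+(\text{a linear combination of smaller monomials}).
\end{equation}
Moreover Proposition \ref{prop:basis} gives
\begin{equation}\label{eq:degweight}
\deg\widetilde m=2h+2i+j+2\epsilon=\omega(m)+(h-j)+2\epsilon.
\end{equation}
In particular
\begin{equation}\label{eq:polar}
\deg\widetilde m\le\omega(m)+1\qquad\text{if $m$ is polar},
\end{equation}
with equality exactly when $j$ is odd and $h=j-1$.

\begin{lemma}\label{lem:reduce}
For each regular monomial $m$ there is an element $f_m\in B$ of the form
\[
f_m=\widetilde m+\sum_{q}c_q\,\widetilde q\qquad(c_q\in k),
\]
where $q$ runs over the polar monomials smaller than $m$. The leading term of $f_m$ is $m$.
\end{lemma}

\begin{proof}
Start with $f=\widetilde m$, written as a polynomial in $u,v,r$. If $f$ contains a polar monomial, let $q$ be the largest one, let $c$ be its coefficient, and replace $f$ by $f-c\,\widetilde q$. By \eqref{eq:triangular} we have $q<m$, and this step removes $q$ without changing the coefficient of any larger monomial. After finitely many steps no polar monomial is left, so the result lies in $B$.
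\end{proof}

\begin{corollary}\label{cor:sequence}
For each $n\ge0$ there is an $f\in B$ with $\deg f\le 2n+1$ such that $\bar f$ is monic of degree $n$ in $v$.
\end{corollary}

\begin{proof}
Take $f=f_m$ with $m=v^n$. Then $\widetilde m=s^n$ has degree $2n$. Every polar monomial $q<m$ has weight at most $2n$, so $\deg\widetilde q\le 2n+1$ by \eqref{eq:polar}. Hence $\deg f\le2n+1$. Since the leading term of $f$ is $v^n$, the polynomial $\bar f$ is monic of degree $n$.
\end{proof}

\begin{example}
The first three nonconstant elements of this sequence are
\begin{align*}
f_v&=s+r=v,\\
f_{v^2}&=s^2+2sr+g=v^2-u^3+20u^2-10uv+10w,\\
f_{v^3}&=s^3+3s^2r+3sg+rg+20ug.
\end{align*}
They give the invariant polynomials $x_0^3f_v$, $x_0^5f_{v^2}$ and $x_0^7f_{v^3}$.
\end{example}

\subsection{Proof of Theorem \ref{thm:precise}}

(1) Using \eqref{eq:rees}, define a homomorphism of graded algebras $\pi:A\to k[X,X^{-1},Y]$ by
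\[
\pi(x_0^ef)=X^e\,\bar f(Y/X^2)\qquad(f\in B,\ \deg f\le e).
\]
Let $e\ge1$. By Lemma \ref{lem:lower} and Corollary \ref{cor:sequence}, the polynomials $\bar f$ which arise are exactly those of degree less than $e/2$ in $v$. Thus $\pi(A_e)$ is spanned by the monomials $X^{e-2n}Y^n$ with $e-2n\ge1$, and so $\pi(A)=k+Xk[X,Y]$.

\medskip

(2) In $\pi(A)$ any product of two homogeneous elements of positive degree lies in $X^2k[X,Y]$. Hence $XY^n$, which has degree $2n+1$, does not lie in the ideal generated by the homogeneous elements of smaller positive degree. It follows that $\pi(A)$ is not Noetherian and needs a generator in every positive odd degree. The same is then true of $A$.

\medskip

(3) The elements $f_m$ constructed in Lemma \ref{lem:reduce} form a basis of $B$, since their leading terms do. We fix $e\ge0$ and determine when $f=\sum_m a_mf_m$ has degree at most $e$. For regular $m$ the coefficient of $\widetilde m$ in $f$ is $a_m$. So by Proposition \ref{prop:basis} it is necessary that
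\begin{equation}\label{eq:necessary}
a_m=0\quad\text{whenever }\deg\widetilde m>e.
\end{equation}

Assume this. If $a_m\ne0$ and $\widetilde q$ occurs in $f_m$ with $q$ polar, then \eqref{eq:polar} and \eqref{eq:degweight} give
\[
\deg\widetilde q\le\omega(q)+1\le\omega(m)+1\le\deg\widetilde m+1\le e+1.
\]
Thus $\deg\widetilde q>e$ is possible only when equality holds throughout. By \eqref{eq:degweight} this forces
\begin{equation}\label{eq:exceptional}
m=u^jv^ir^j,\qquad j\text{ even},\qquad 2i+3j=e.
\end{equation}

Consider such an $m$. For any monomial $u^av^br^c$, the part of highest weight of the associated basis element is $u^a(v-r)^br^c$. Therefore all the monomials of weight $e$ met in the construction of $f_m$ have exponent $j$ in $u$. If $i=0$, none of them is polar. If $i\ge1$, the only one which gives equality in \eqref{eq:polar} is
\[
q=u^jv^{i-1}r^{j+1}.
\]
This is the largest polar monomial in $\widetilde m$, where it has coefficient $-i$, so $\widetilde q$ occurs in $f_m$ with coefficient $i\neq0$. Different monomials $m$ give different monomials $q$, so these terms cannot cancel in $f$.

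We conclude that $\deg f\le e$ if and only if \eqref{eq:necessary} holds and $a_m=0$ for all $m$ as in \eqref{eq:exceptional} with $i\ge1$. For a regular monomial $m=u^av^iw^{2l+\epsilon}$ we have $\deg\widetilde m=2a+2i+6l+5\epsilon$. Hence
\begin{align*}
\dim A_e={}&\#\{(a,i,l,\epsilon): 2a+2i+6l+5\epsilon\le e\}\\
&-\#\{(i,l): i\ge1,\ 2i+6l=e\},
\end{align*}
where $a,i,l\ge0$ and $\epsilon\in\{0,1\}$. Summing over $e$ gives the stated series. \hfill$\Box$

\medskip

This completes the proof of Theorem \ref{mainthm}.

\begin{rem}
The dimensions of $A_0,\ldots,A_9$ are $1,1,2,3,5,7,11,14,19,24$. Although $A$ is not finitely generated, its Hilbert series is a rational function.
\end{rem}

\section{Linear actions in at most five variables}

The algebra studied in \S2 has transcendence degree four. We will deduce Theorem \ref{thm:six} from the fact that no linear action of a unipotent group gives a counterexample of smaller transcendence degree. The proof follows Zariski's method \cite{Za} of describing invariants as rational functions with prescribed poles on a projective surface.

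\begin{prop}\label{prop:three}
Let $k$ be algebraically closed of characteristic zero, and let $U\subseteq\GL(V)$ be a unipotent algebraic group. If $R=k[V]^U$ has transcendence degree at most three, then it is finitely generated.
\end{prop}

\begin{proof}
Adding a trivial summand to $V$ replaces $R$ by a polynomial ring over $R$, so we may assume that the transcendence degree is exactly three. Fix a nonzero invariant linear form $x_0$. Let $K$ be the field of quotients of homogeneous invariants of equal degree. The field of fractions of $R$ is $K(x_0)$, so $K$ is the function field of a nonsingular projective surface $\Sigma$. Writing $\PP$ for the projective space of lines in $V$, we have a dominant rational map $\phi:\PP\dashrightarrow\Sigma$.

\smallskip

\emph{Step 1: comparing divisors.} Let $\Delta\subset\PP$ be the prime divisor defined by an irreducible form $f$. If $f\notin R$, then $f$ divides no nonzero invariant, by Lemma \ref{lem:unip}. In this case $\ord_\Delta$ is trivial on $K$ and $\Delta$ dominates $\Sigma$.

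If $f\in R$ we call $\Delta$ invariant. Given a second invariant prime divisor $\Delta'$, with equation $f'$, the function $f^{\deg f'}/(f')^{\deg f}\in K$ has a zero along $\Delta$ and a pole along $\Delta'$. Hence the invariant prime divisors induce nontrivial and pairwise inequivalent valuations on $K$.

The residue field of $\ord_\Delta$ has transcendence degree $\dim\PP-1$ over $k$. It has transcendence degree at most $\dim\PP-2$ over the residue field of $\ord_\Delta|_K$. So for invariant $\Delta$ the latter field has transcendence degree one, and the centre of $\ord_\Delta|_K$ becomes a curve after finitely many blow-ups of $\Sigma$ \cite[Lemma 2.45]{KM}. Only finitely many divisors are contracted to points by $\phi$, because $\phi$ is flat on a dense open subset of $\PP$. After blowing up $\Sigma$ we may therefore assume that each invariant $\Delta$ dominates a curve $\Gamma_\Delta\subset\Sigma$. These curves are distinct, and
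\[
\ord_\Delta|_K=n_\Delta\ord_{\Gamma_\Delta}
\]
for some positive integer $n_\Delta$.

Let $Z$ be the union of the irreducible curves of $\Sigma$ which are not of the form $\Gamma_\Delta$. There are finitely many of them, since any curve which meets the image of the flat locus of $\phi$ is dominated by a divisor. No prime divisor of $\PP$ is mapped into $Z$. Thus $\phi$ restricts to a morphism
\[
\phi:\PP'\to\Sigma\setminus Z,
\]
where $\PP'$ is open in $\PP$ with complement of codimension at least two.

Let $\Delta_0=\{x_0=0\}$, and let $H$ be the $\QQ$-divisor $\Gamma_{\Delta_0}/n_{\Delta_0}$. For $\psi\in K^*$ the function $x_0^e\psi$ is a polynomial exactly when $\divi(\psi)+e\Delta_0\ge0$ on $\PP$. Therefore
\begin{equation}\label{eq:sections}
R_e=x_0^e\cdot H^0\bigl(\Sigma\setminus Z,\ \OO(\lfloor eH\rfloor)\bigr).
\end{equation}
If $f\in R_e$ defines the prime divisor $\Delta$, then the divisor of $f/x_0^e$ on $\Sigma\setminus Z$ is $\Gamma_\Delta/n_\Delta-eH$. So every curve in $\Sigma\setminus Z$ is $\QQ$-linearly equivalent there to a positive multiple of $H$.

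\smallskip

\emph{Step 2: $Z$ is negative definite.} A general plane in $\PP$ dominates $\Sigma$ and meets $\PP\setminus\PP'$ in a finite set. Two general lines $L_1,L_2$ in this plane lie in $\PP'$. Their images are distinct complete curves which meet each other and do not meet $Z$. The cycles $\phi_*L_1$ and $\phi_*L_2$ belong to a connected family, so they have the same numerical class $\Lambda$. Thus $\Lambda^2>0$, and $\Lambda$ is orthogonal to every component of $Z$.

By the Hodge index theorem, a divisor $W$ supported on $Z$ has $W^2<0$ unless it is numerically trivial. Suppose that $W$ is numerically trivial, and write $W=W_1-W_2$ with $W_1,W_2$ effective and without common components. Then $W_1^2=W_1\cdot W_2\ge0$, so $W_1$ and $W_2$ are numerically trivial, and being effective they are zero. Hence the intersection matrix of $Z$ is negative definite.

\smallskip

\emph{Step 3: contracting $Z$.} A regular $1$-form or $2$-form on $\Sigma\setminus Z$ pulls back to a regular form on $\PP'$. This extends to $\PP$ and is therefore zero. In characteristic zero the pull-back of forms by a dominant map is injective, so the original form is zero too. It follows that $H^0(\Sigma,\Omega^1_\Sigma)=0$, whence $H^1(\Sigma,\OO_\Sigma)=0$ by Hodge symmetry. It also follows that
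\[
H^2(\Sigma,\OO(-W))\cong H^0(\Sigma,\Omega^2_\Sigma(W))^*=0
\]
for every nonzero effective divisor $W$ supported on $Z$. The exact sequence
\[
H^1(\Sigma,\OO_\Sigma)\to H^1(W,\OO_W)\to H^2(\Sigma,\OO(-W))
\]
now gives $H^1(W,\OO_W)=0$, and so $\chi(\OO_W)\ge1$.

By Theorem \ref{thm:artin} we can identify $\Sigma\setminus Z$ with the complement of a finite set in a normal projective surface $\overline\Sigma$. By Step 1, a hyperplane section of $\overline\Sigma$ is $\QQ$-linearly equivalent to a positive multiple of $H$. So $H$ is $\QQ$-Cartier and ample on $\overline\Sigma$. By \eqref{eq:sections},
\[
R\cong\bigoplus_{e\ge0}H^0\bigl(\overline\Sigma,\OO(\lfloor eH\rfloor)\bigr)
\]
is the section ring of an ample $\QQ$-divisor on a normal projective variety, and is therefore finitely generated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:six}]
For $n\ge6$ add a trivial summand to the representation in Theorem \ref{mainthm}. The invariants then form a polynomial ring over $A$, which maps onto $A$ and so is not finitely generated.

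Now let $n\le5$ and let $G\subseteq\GL(V)$, where $V=k^n$. Forming invariants commutes with extension of the ground field, and finite generation is unaffected by such an extension. So we may assume that $k$ is algebraically closed. We may also replace $G$ by its Zariski closure. If $U$ is the unipotent radical of $G$, then
\[
k[V]^G=(k[V]^U)^{G/U}.
\]
By Theorem \ref{thm:classical}(i) it is enough to show that $k[V]^U$ is finitely generated.

Let $d$ be the largest dimension of a $U$-orbit. If $d=0$ then $U$ is trivial. If $d\ge2$ then $k[V]^U$ has transcendence degree at most three by Lemma \ref{lem:unip}, and Proposition \ref{prop:three} applies.

If $d=1$, choose a subgroup $U'\cong\Ga$ of $U$. For every point $p$ not fixed by $U'$, the curve $U'p$ is dense in the irreducible curve $Up$. A $U'$-invariant polynomial is therefore constant on $Up$. Such points $p$ are dense in $V$, so $k[V]^U=k[V]^{U'}$, and this algebra is finitely generated by Theorem \ref{thm:classical}(ii).
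\end{proof}

\section{Centres of enveloping algebras}

It remains to prove Corollary \ref{cor:lie}. For a nilpotent Lie algebra $\lieg$, symmetrisation is an algebra isomorphism from $\Sym(\lieg)^{\lieg}$ onto the centre of the enveloping algebra \cite[Proposition 4.8.12]{Di}. Here $\Sym(\lieg)^{\lieg}$ is the centre of $\Sym(\lieg)$ for its Poisson bracket. It is also the algebra of invariants of a unipotent group acting linearly on $\lieg^*$, namely by the coadjoint action.

\begin{proof}[Proof of Corollary \ref{cor:lie}]
Let $\lieg$ be the nilpotent Lie algebra with basis $d_1,d_2,x_0,\ldots,x_5$ and brackets
\[
[d_1,x_i]=x_{i-1},\qquad[d_2,x_i]=x_{i-3}+x_{i-4},\qquad[d_1,d_2]=[x_i,x_j]=0.
\]
For $f\in\Sym(\lieg)$ we have
\[
\{f,x_1\}=x_0\frac{\partial f}{\partial d_1},\qquad\{f,x_3\}=x_2\frac{\partial f}{\partial d_1}+x_0\frac{\partial f}{\partial d_2}.
\]
An invariant $f$ therefore involves neither $d_1$ nor $d_2$. It follows that $\Sym(\lieg)^{\lieg}$ is the algebra $A$ of Theorem \ref{mainthm}, which is not finitely generated.

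Conversely let $\lieg$ be nilpotent of dimension at most seven. Finite generation can be read off from the lists in \cite{Oo}, but it also follows quickly from \S3. We may assume that $k$ is algebraically closed and that $\lieg$ is not abelian. If some coadjoint orbit has dimension at least four, then Lemma \ref{lem:unip} and Proposition \ref{prop:three} apply.

Otherwise the alternating forms $\xi([\,\cdot\,,\cdot\,])$, for $\xi\in\lieg^*$, all have rank at most two. They thus make up a linear space of decomposable elements of $\bigwedge^2\lieg^*$. The elements of such a space either have a common factor $\alpha\in\lieg^*$, or all lie in $\bigwedge^2M$ for a three-dimensional subspace $M\subseteq\lieg^*$.

In the first case $\liea=\ker\alpha$ is an abelian subalgebra of codimension one, and it is an ideal because $\lieg$ is nilpotent. Write $\lieg=kd\oplus\liea$. For $x\in\liea$ we have $\{f,x\}=[d,x]\,\partial f/\partial d$, so the invariants form the kernel of $\operatorname{ad}d$ on $\Sym(\liea)$. This is finitely generated by Theorem \ref{thm:classical}(ii).

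In the second case the annihilator $\liez$ of $M$ is central and has codimension three in $\lieg$. By Lemma \ref{lem:unip}, $\Sym(\lieg)^{\lieg}$ is a unique factorisation domain of transcendence degree one over $\Sym(\liez)$. By \cite[Theorem 4.1]{AHE}, a unique factorisation domain which has transcendence degree one over a unique factorisation domain $S$, and lies between $S$ and a polynomial ring over $S$, is a polynomial ring in one variable over $S$. Taking $S=\Sym(\liez)$ completes the proof.
\end{proof}

\end{document}
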